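\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{thm}

\newcommand{\m}{\mathfrak m}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\ewt}{\operatorname{ewt}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}

\title[Dimension of the moduli of singular curves]{Dimension of the moduli of curve singularities and of reduced curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

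\begin{document}

\begin{abstract}
We compute the dimension of the variety of reduced curve singularities with given normalization and given $\delta$-invariant, in any characteristic. From this we obtain the dimension of the moduli stack of connected reduced curves of genus $g$ with a bounded number of irreducible components. For integral curves it equals $3g-3$ if $g\le 15$, and $\lfloor g^2/8\rfloor+g-2$ if $g\ge 16$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This paper is concerned with the number of parameters on which a singular curve can depend. A reduced curve singularity with $r$ branches over an algebraically closed field $k$ is a local subalgebra $R$ of finite codimension $\delta$ in $V=k[[t_1]]\times\cdots\times k[[t_r]]$. For fixed $\delta$ and $r$, these subalgebras form a projective variety $T_{\delta,r}$, in general reducible. Such varieties of subalgebras were introduced by S. Ishii \cite{Is} in 1980 under the name of {\it territories}. They can be very large. In 1975, D. Mumford \cite{M} exhibited families of unibranch singularities whose dimension is quadratic in $\delta$. Since smooth curves of genus $g$ depend on only $3g-3$ parameters, he concluded that some integral curves cannot be smoothed. Further non-smoothable singularities, namely unions of general lines through a point, were studied by H. Pinkham \cite{Pi} and G.-M. Greuel \cite{G}. These constructions give lower bounds for the number of parameters, and they leave open whether larger families exist.

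Our first aim is to find the exact dimension of $T_{\delta,r}$. When $r=1$, the variety is stratified by the value semigroup $S$ of $R$. The dimension of a stratum is at most the number of pairs $(a,h)$ in which $a$ is a minimal generator of $S$ and $h>a$ is a gap. This number is the {\it effective weight} of $S$, introduced by N. Pflueger \cite{Pf} in the study of Weierstrass points. He conjectured that it is at most $\lfloor(\delta+1)^2/8\rfloor$ when $S$ has $\delta$ gaps. We neither assume nor prove his conjecture. Instead, we show that the equations of the stratum which involve the largest gap of $S$ are enough to force this bound on its dimension. A degeneration then takes care of singularities with several branches, and we arrive at the following.

\begin{thm}[Theorem \ref{main}]\label{1.1}
Let $\delta\ge1$ and $1\le r\le\delta+1$. Then
$$
\dim T_{\delta,r}=
\begin{cases}
\ \lfloor(\delta+1)^2/8\rfloor & \ \ (4r\le 3(\delta+1)),\\
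\ (\delta+1-r)(2r-\delta-1) & \ \ (4r>3(\delta+1)).
\end{cases}
$$
\end{thm}

In particular, no family of unibranch singularities is larger than the largest of Mumford's families.

Our second aim is the global problem. Let $\calU_g^c$ be the moduli stack of connected reduced proper curves of arithmetic genus $g$ with at most $c$ irreducible components. These stacks are of finite type, and they exhaust the stack of all connected reduced curves of genus $g$ (\cite[Appendix B]{Sm}). S. Bozlee, C. Guevara, and D. Smyth \cite{BGS} described reduced curves by means of strata which are fibered in territories over moduli of smooth pointed curves. Theorem \ref{1.1} allows us to compare the dimensions of all such strata.

\begin{thm}[Theorem \ref{global}, Corollary \ref{integral}]\label{1.2}
Let $g\ge1$ and $c\ge1$, and set
$$\Theta=\max_{0\le j\le g}\,\{(j-2)(g+c-2j-5)-7\}.$$
Then $\dim\calU_g^c=3g-3+\max\{0,\Theta\}$. In particular, the stack of integral curves of arithmetic genus $g$ has dimension
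$$
\dim\calU_g^1=
\begin{cases}
\ 3g-3 & \ \ (g\le15),\\
\ \lfloor g^2/8\rfloor+g-2 & \ \ (g\ge16).
\end{cases}
$$
\end{thm}

When $\Theta>0$, we also determine all irreducible components of maximal dimension. Their general members have rational components and a single singular point, which is a union of lines. The lower bounds in both theorems come from the classical constructions quoted above. Our contribution consists of the matching upper bounds and the description of the largest components, which to our knowledge are new.

The remaining sections are arranged as follows. Section \ref{sec2} recalls territories, Mumford's families, and the stack of reduced curves. Theorem \ref{1.1} is proved in Section \ref{sec3}, in a form which also takes the multiplicity into account. Section \ref{sec4} contains the proof of Theorem \ref{1.2} and its consequences.

In the whole paper, $k$ is an algebraically closed field of arbitrary characteristic. Varieties need not be irreducible, and subalgebras contain the identity. We write $V=\prod_{i=1}^r k[[t_i]]$ and denote by $J$ the Jacobson radical of $V$. The symbols $[a,b]$, $(a,b]$, and so on, stand for intervals of integers.

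\section{Territories and the stack of reduced curves}\label{sec2}

This section collects the definitions and known facts that we need. We start with the local objects.

Let $R$ be a $k$-subalgebra of $k+J$ with $\dim_kV/R=\delta$, where $1\le\delta<\infty$. The annihilator $\mathfrak c$ of the $R$-module $V/R$ is an ideal of finite codimension in $V$. Hence $R$ is a complete Noetherian local ring of dimension one with normalization $V$, conductor $\mathfrak c$, and maximal ideal $\m=R\cap J$. The following bound is classical.

\begin{prop}[{\cite[Chapter IV, \S11]{Se}}]\label{conductor}
$\dim_kV/\mathfrak c\le2\delta$. In particular, $J^{2\delta}\subseteq R$.
\end{prop}

Thus $R$ is determined by the subspace $R/J^{2\delta}$ of $V/J^{2\delta}$.

\begin{defn}[cf. \cite{Is}]
We denote by $T_{\delta,r}$ the set of $k$-subalgebras $R\subseteq k+J$ with $\dim_kV/R=\delta$. It is a closed subvariety of the Grassmannian of subspaces of codimension $\delta$ in $V/J^{2\delta}$.
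\end{defn}

Replacing $J^{2\delta}$ by a smaller ideal of finite codimension does not change this variety. The multiplicity of $R\in T_{\delta,r}$ is $\rme(R)=\dim_kV/\m V$, and $r\le\rme(R)\le\delta+1$ because $R\subseteq k+\m V$. For an ideal $I\subseteq J$ of finite codimension and an integer $e$ with $r\le e\le\delta+1$, we set
$$T(I)=\{R\in T_{\delta,r}\mid R\subseteq k+I\},\qquad T_{\delta,r}^{\ge e}=\{R\in T_{\delta,r}\mid \rme(R)\ge e\}.$$
Then $T_{\delta,r}^{\ge e}$ is the union of the closed subsets $T(I)$, where $I$ runs over the finitely many ideals of $V$ of codimension $e$ contained in $J$. Note that $T_{\delta,r}^{\ge r}=T_{\delta,r}$.

Mumford's construction works with any number of branches.

\begin{lem}[cf. \cite{M}]\label{mumford}
Let $I\subseteq J$ be an ideal of codimension $e$ in $V$, and suppose that $j=\delta+1-e$ satisfies $0\le j\le e$. Then
$$\Gr(I)=\{R\in T(I)\mid I^2\subseteq R\}$$
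is a Grassmannian of dimension $j(e-j)=j(\delta+1-2j)$.
\end{lem}

\begin{proof}
The ideal $I$ is generated by a non-zerodivisor, so $\dim_kI/I^2=e$. For every subspace $\m$ with $I^2\subseteq\m\subseteq I$, the sum $k+\m$ is a subalgebra. It has codimension $\delta$ in $V$ exactly when $\m$ has codimension $j$ in $I$.
\end{proof}

We turn to the global objects. For a $k$-scheme $B$, let $\calU_g^c(B)$ be the groupoid of proper, flat, finitely presented algebraic spaces over $B$ whose geometric fibers are connected reduced curves of arithmetic genus $g$ with at most $c$ irreducible components.

\begin{thm}[J. Hall, {\cite[Appendix B]{Sm}}]
$\calU_g^c$ is an algebraic stack of finite type over $k$.
\end{thm}

Dimensions are taken in the sense of stacks, so the smooth curves form an open substack of dimension $3g-3$.

\section{Dimension of $T_{\delta,r}$}\label{sec3}

We fix $\delta\ge1$ and put $d=\delta+1$. Let us first consider the case $r=1$, so that $V=k[[t]]$. The orders of the non-zero elements of $R\in T_{\delta,1}$ form a numerical semigroup with $\delta$ gaps. For such a semigroup $S$, let $T_S\subseteq T_{\delta,1}$ be the locally closed set of subalgebras with value semigroup $S$. There are only finitely many of these sets.

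Let $M=S\setminus\{0\}$. For each $\ell\ge1$, we set
$$M_\ell=\{s\in M\mid s+\ell\notin S\}.$$
If $s,s'\in M$ and $s+s'\in M_\ell$, then $s,s'\in M_\ell$. Let $A_\ell$ be the vector space of functions $\varphi:M_\ell\to k$ such that
$$\varphi(s+s')=\varphi(s)+\varphi(s')\quad\text{whenever $s,s'\in M$ and $s+s'\in M_\ell$},$$
and define $\tau(S)=\sum_{\ell\ge1}\dim_kA_\ell$. We write $\ewt(S)$ for the effective weight, that is, the number of pairs $(a,h)$ with $a$ a minimal generator of $S$ and $h>a$ a gap. Our starting point is a tangent space estimate, which uses the action of the multiplicative group in the standard way (cf. \cite{Pi}).

\begin{prop}\label{tangent}
$\dim T_S\le\tau(S)\le\ewt(S)$.
\end{prop}

\begin{proof}
For $R\in T_S$ and $s\in M$, there is a unique element of $R$ of the form
$$y_s=t^s+\sum_{h\notin S,\ h>s}x_{s,h}t^h\qquad(x_{s,h}\in k).$$
A series $\sum_ub_ut^u$ lies in $R$ if and only if
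$$b_h=\sum_{u\in M,\ u<h}b_ux_{u,h}\quad\text{for every gap $h$}.$$
Applying this to the products $y_sy_{s'}$, we realize $T_S$ as a closed subset of the affine space with coordinates $x_{s,h}$. The substitutions $t\mapsto\alpha t$ $(\alpha\in k^\times)$ preserve $T_S$ and act on $x_{s,h}$ with the positive weight $h-s$. Hence every irreducible component of $T_S$ contains the origin, and $\dim T_S$ is at most the dimension of the tangent space there.

The coefficient of $t^{s+s'}$ in $y_sy_{s'}$ is $1$, and all its other coefficients vanish at the origin. So, for a gap $h>s+s'$, the linear part of the corresponding equation is
$$x_{s,h-s'}+x_{s',h-s}=x_{s+s',h}.$$
These linear equations say that $s\mapsto x_{s,s+\ell}$ belongs to $A_\ell$ for every $\ell$. This proves the first inequality. The second holds because an element of $A_\ell$ is determined by its values on the minimal generators that lie in $M_\ell$.
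\end{proof}

Our goal in this section is the theorem below.

\begin{thm}\label{main}
Let $1\le r\le e\le\delta+1$. Then
$$\dim T_{\delta,r}^{\ge e}=\max\{\,j(\delta+1-2j)\mid j\in\mathbb Z,\ 0\le j\le\delta+1-e\,\}.$$
This number is $\lfloor(\delta+1)^2/8\rfloor$ if $4e\le3(\delta+1)$, and $(\delta+1-e)(2e-\delta-1)$ otherwise.
\end{thm}

The proof rests on several estimates for a numerical semigroup $S$ with $\delta$ gaps. In these estimates, $e=\min M$ is the multiplicity of $S$ and $F$ is its largest gap. We denote by
$$a_1<a_2<\cdots<a_n$$
those minimal generators of $S$ which are smaller than $F$. They are pairwise incongruent modulo $e$, and $a_1=e$ if $n\ge1$. Exactly $d-e$ gaps are larger than $e$. We will repeatedly use the fact that no element of $S$ smaller than $F$ is congruent to $F$ modulo $e$.

The first estimate deals with large multiplicity.

\begin{lem}\label{large}
Let $j=d-e$ and suppose that $e\ge2j$. Then $\ewt(S)\le j(e-j)$. The inequality is strict if $e>2j$ and $F>2e$.
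\end{lem}

\begin{proof}
If $F<2e$, then $[e,2e)$ consists of $j$ gaps and $e-j$ elements of $S$. Hence $n\le e-j$, and $\ewt(S)\le j(e-j)$.

Suppose that $F>2e$. Let $p$ be the number of gaps in $[e,F-e]$, and let $q$ be the number of gaps in $(F-e,F]$. Then $p+q=j$, and $p\ge1$ since $F-e$ is a gap. The map $s\mapsto F-s$ sends $M\cap[e,F-e]$ injectively to gaps in the same interval. So each of the first $p$ gaps exceeds at most $p$ minimal generators. Moreover, each $a_i$ is congruent modulo $e$ to an element of $S\cap(F-e,F]$, whence $n\le e-q$. Therefore
$$\ewt(S)\le p^2+q(e-q)=j(e-j)-p(e-2j),$$
and both assertions follow.
\end{proof}

Next we treat the case where the generators are small compared with $F$.

\begin{lem}\label{small}
Suppose that $n\le1$, or that $n\ge2$ and $a_{n-1}+a_n<F$. Then $\ewt(S)\le n(d-2n)$.
\end{lem}

\begin{proof}
Let $\gamma_i$ be the number of gaps in $(e,a_i)$. Then
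$$\ewt(S)=n(d-e)-\sum_{i=1}^n\gamma_i.$$
This settles the case $e\ge2n$, which includes the case $n\le1$ because $e\ge2$. So we assume that $n\ge2$ and $e\le2n-1$.

For $i\le n-1$ and $i'\le n$ we have $a_i+a_{i'}<F$, so that $a_i\not\equiv F-a_{i'}\pmod e$. Hence the $2n-1$ integers
$$a_1,\ \ldots,\ a_{n-1},\ F-a_1,\ \ldots,\ F-a_n$$
are pairwise incongruent. It follows that $e=2n-1$, and that they represent all residue classes. The integer $a_n$ is congruent neither to $a_i$ nor to $F-a_i$ when $i<n$. Thus $F\equiv2a_n\pmod e$. Since $F\notin S$, this gives $F\le2a_n-e$, and so
$$a_n-e\ge F-a_n>a_{n-1}\ge e.$$

For $1\le i\le n$, let $z_i$ be the integer in $[a_n-e,a_n)$ congruent to $F-a_i$. The $z_i$ are distinct and lie in $(e,a_n)$. The integer $z_n=a_n-e$ is a gap, because $a_n$ is a minimal generator. For $i<n$, the sum $z_i+a_i$ is smaller than $F$ and congruent to $F$, so $z_i$ is a gap as well. Hence $\gamma_n\ge n$, and $\ewt(S)\le n(d-e)-n=n(d-2n)$.
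\end{proof}

In the remaining case we work with $\tau(S)$, and we sort the gaps by means of the reflection $y\mapsto F-y$. Let
$$c_1<c_2<\cdots<c_\nu$$
be the elements of $M+M$ smaller than $F$, and let
$$K=\{y\in[0,F]\mid y\notin M\text{ and }F-y\notin M\}.$$
The set $K$ is stable under the reflection and contains $0$ and $F$. The set $[0,F]\setminus M$ has $d$ elements, and it is the disjoint union of $K$ and $\{F-s\mid s\in M,\ s<F\}$. Hence
$$|K|=d-n-\nu.$$
For $y\in[0,F]$, we denote by $n(y)$ the number of minimal generators smaller than $y$. For $1\le i\le\nu$, we set
$$D_i=\{s\in M\mid c_i-s\in M\}.$$
Since $c_i\in M_{F-c_i}$, we have $D_i\subseteq M_{F-c_i}$. Let $\rho_i$ be the dimension of the space of restrictions to $D_i$ of the functions in $A_{F-c_i}$.

\begin{lem}\label{reflect}
With this notation, we have the following.
\begin{enumerate}[$(1)$]
\item $\tau(S)\le\sum_{y\in K}n(y)+\sum_{i=1}^\nu\rho_i$.
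\item $\rho_i\le1+\lfloor i/2\rfloor$ for $1\le i\le\nu$.
\item If $y\in K$ and $n(y)+n(F-y)>n$, then $n(y)+n(F-y)\le\nu+1$.
\item Suppose that $n\ge2$ and $a_{n-1}+a_n>F$. Then $\rho_i\le n-1$ for all $i$, and $n(y)+n(F-y)\le2n-2$ for all $y\in K$.
\end{enumerate}
\end{lem}

\begin{proof}
$(1)$ Let $a\in M_\ell$ be a minimal generator. Then $a+\ell$ is a gap, so either $a+\ell\in K$ or $F-\ell-a\in M$. In the latter case $F-\ell=c_i$ for some $i$, and $a\in D_i$. Therefore $\dim_kA_\ell$ is at most the number of minimal generators $a$ with $a+\ell\in K$, plus $\rho_i$ if $F-\ell=c_i$. Now take the sum over $\ell\ge1$.

$(2)$ If $s\in D_i$, then $s+e\in M+M$ and $s+e\le c_i$. Hence $|D_i|\le i$. Every $\varphi\in A_{F-c_i}$ satisfies
$$\varphi(s)+\varphi(c_i-s)=\varphi(c_i)\qquad(s\in D_i).$$
If $c_i/2\notin D_i$, then $\varphi|_{D_i}$ is determined by $\varphi(c_i)$ and the values at the elements $s<c_i/2$ of $D_i$. If $c_i/2\in D_i$, then $\varphi(c_i)=2\varphi(c_i/2)$, and $\varphi|_{D_i}$ is determined by the values at the elements $s\le c_i/2$ of $D_i$. In both cases $\rho_i\le1+\lfloor|D_i|/2\rfloor$.

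$(3)$ Let $X$ and $Y$ be the sets of minimal generators smaller than $y$ and $F-y$, respectively. Each has at most $n$ elements, so both are non-empty. As for any two non-empty finite sets of integers, $|X+Y|\ge|X|+|Y|-1$. On the other hand, $X+Y\subseteq\{c_1,\ldots,c_\nu\}$.

$(4)$ If a sum of elements of $M$ lies in $D_i$, then so does each summand. Thus, for $\varphi\in A_{F-c_i}$, the restriction $\varphi|_{D_i}$ is determined by the values on those of $a_1,\ldots,a_n$ which lie in $D_i$. So $\rho_i\le n-1$ unless both $a_{n-1}$ and $a_n$ lie in $D_i$. If they do, then
$$\varphi(a_n)=\varphi(a_{n-1})+\varphi(c_i-a_{n-1})-\varphi(c_i-a_n).$$
Since $c_i<F<a_{n-1}+a_n$, the three arguments on the right are elements of $D_i$ smaller than $a_n$. Hence $\varphi(a_n)$ is determined by the values on the other generators, and again $\rho_i\le n-1$.

Finally, if $n(y)+n(F-y)\ge2n-1$, then one of $y$ and $F-y$ exceeds $a_n$ and the other exceeds $a_{n-1}$. This contradicts $a_{n-1}+a_n>F$.
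\end{proof}

These estimates combine to give the central inequality.

\begin{prop}\label{key}
$\tau(S)\le d^2/8$.
\end{prop}

\begin{proof}
Since $n(d-2n)\le d^2/8$, Proposition \ref{tangent} and Lemma \ref{small} allow us to assume that $n\ge2$ and $a_{n-1}+a_n>F$. Let $\lambda$ be the largest of the integers
$$n(y)+n(F-y)\quad(y\in K),\qquad 2\rho_i\quad(1\le i\le\nu).$$
For $y=0$ and $y=F$ we have $n(y)+n(F-y)=n$. Together with Lemma \ref{reflect} (4), this shows that $n\le\lambda\le2n-2$. Set $\Delta=\sum_{i=1}^\nu(\lambda-2\rho_i)$, which is a sum of non-negative terms. By Lemma \ref{reflect} (1) and the symmetry of $K$,
\begin{align*}
2\tau(S)&\le\sum_{y\in K}\bigl(n(y)+n(F-y)\bigr)+\sum_{i=1}^\nu2\rho_i\\
&\le\lambda|K|-2(\lambda-n)+\lambda\nu-\Delta\\
&=\lambda(d-\lambda)+(\lambda-2)(\lambda-n)-\Delta,
\end{align*}
where the last line uses $|K|+\nu=d-n$. Because $\lambda(d-\lambda)\le d^2/4$, it is enough to show that
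$$\Delta\ge(\lambda-2)(\lambda-n).$$

This is clear if $\lambda=n$. Suppose that $\lambda>n$. Then $\nu\ge\lambda-2$: this follows from Lemma \ref{reflect} (2) if $\lambda=2\rho_i$ for some $i$, and from Lemma \ref{reflect} (3) otherwise. Keeping only the first $\lambda-2$ terms of $\Delta$ and applying Lemma \ref{reflect} (2) to them, we get
$$\Delta\ge\sum_{i=1}^{\lambda-2}\left(\lambda-2-2\left\lfloor\frac i2\right\rfloor\right)=(\lambda-2)^2-2\left\lfloor\frac{(\lambda-2)^2}{4}\right\rfloor\ge\frac{(\lambda-2)^2}{2}.$$
The inequality $\lambda\le2n-2$ is equivalent to $(\lambda-2)/2\ge\lambda-n$, so the required bound follows.
\end{proof}

To pass to several branches, we let the branches collide. Let $I=\prod_{i=1}^rt_i^{e_i}k[[t_i]]$ with all $e_i\ge1$, and let $e=\sum_ie_i\le d$. Choose distinct elements $p_1,\ldots,p_r\in k$. For $z\in k$, we set
$$u_z=\prod_{i=1}^r(t-zp_i)^{e_i},\qquad B_z=k[t]/(u_z^{2\delta}).$$
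Since $u_z$ is monic, the algebras $B_z$ form a vector bundle over $\mathbb A^1$. The subspaces $k+u_zB_z$, $u_zB_z$, and $u_z^2B_z$ form subbundles. Let $\calT$ be the set of pairs $(z,R)$, where $R$ is a subalgebra of codimension $\delta$ in $B_z$ contained in $k+u_zB_z$. It is closed in a Grassmann bundle, so $\calT\to\mathbb A^1$ is proper.

\begin{lem}\label{collide}
Over $\mathbb A^1\setminus\{0\}$, the variety $\calT$ is isomorphic to $(\mathbb A^1\setminus\{0\})\times T(I)$. Its fiber over $0$ is $T_{\delta,1}^{\ge e}$. Let $Z$ be an irreducible closed subset of $T(I)$, and let $\calZ$ be the closure of $(\mathbb A^1\setminus\{0\})\times Z$ in $\calT$. Then the fiber $\calZ_0$ over $0$ has dimension $\dim Z$. In particular,
$$\dim T(I)\le\dim T_{\delta,1}^{\ge e}.$$
\end{lem}

\begin{proof}
We have $B_1\cong V/I^{2\delta}$ by the Chinese remainder theorem, and $B_0=k[[t]]/(t^{2\delta e})$. By Proposition \ref{conductor}, the fibers over $1$ and $0$ are $T(I)$ and $T_{\delta,1}^{\ge e}$. For $z\ne0$, the substitution $t\mapsto t/z$ is an isomorphism $B_1\to B_z$ carrying $u_1B_1$ onto $u_zB_z$. This gives the product structure. The variety $\calZ$ is irreducible of dimension $\dim Z+1$, and it is proper and dominant over $\mathbb A^1$. So $\calZ_0$ is non-empty, and it has dimension $\dim Z$ by the principal ideal theorem.
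\end{proof}

We can now prove the theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Put $f(j)=j(d-2j)$, and let $\mu$ be the maximum of $f$ on the integers $0\le j\le d-e$. The identity
$$f(j)=\frac{d^2}{8}-\frac{(d-4j)^2}{8}$$
shows that $f$ is increasing for $j\le d/4$, and that $f(j)=\lfloor d^2/8\rfloor$ at an integer $j$ nearest to $d/4$. This yields the two stated values of $\mu$.

Choose $j\in[0,d-e]$ with $f(j)=\mu$. Since $\mu\ge0$, we have $j\le d-j$. Since $d-j\ge e\ge r$, there is an ideal $I\subseteq J$ of codimension $d-j$ in $V$. Then $\Gr(I)\subseteq T_{\delta,r}^{\ge e}$, so $\dim T_{\delta,r}^{\ge e}\ge\mu$ by Lemma \ref{mumford}.

For the opposite inequality we may assume that $r=1$, by Lemma \ref{collide}. Let $S$ be a semigroup with $\delta$ gaps and multiplicity $e'\ge e$, and put $j'=d-e'$. We must show that $\dim T_S\le\mu$. If $e'\ge2j'$, then Proposition \ref{tangent} and Lemma \ref{large} give $\dim T_S\le f(j')\le\mu$. If $e'<2j'$, then $e\le e'<2d/3$, so $\mu=\lfloor d^2/8\rfloor$. In this case $\dim T_S\le\mu$ by Propositions \ref{tangent} and \ref{key}.
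\end{proof}

When there are many branches, the same argument identifies the largest component. This will be needed in Section \ref{sec4}.

\begin{cor}\label{unique}
Let $j=\delta+1-r$, and suppose that $j\ge2$ and $r\ge3j-1$. Then $\dim T_{\delta,r}=j(r-j)$, and $\Gr(J)$ is the only irreducible component of this dimension. A general member of $\Gr(J)$ is the completed local ring at the origin of a union of $r$ lines through the origin of $\mathbb A^{r-j}$.
\end{cor}

\begin{proof}
We keep the function $f$ from the last proof. Since $f(j)-f(j-1)=r-3j+2>0$ and $f$ is concave, we have $f(j')<f(j)$ for all $j'<j$. Hence $\dim T_{\delta,r}=f(j)=j(r-j)$. Note also that $r\ge2j+1$.

Let $Z$ be an irreducible component of dimension $f(j)$, and apply Lemma \ref{collide} with $I=J$. We obtain a closed subset $\calZ_0\subseteq T_{\delta,1}^{\ge r}$ of dimension $f(j)$. By Lemma \ref{large}, a stratum $T_S\subseteq T_{\delta,1}^{\ge r}$ has dimension less than $f(j)$ unless $S$ has multiplicity $r$ and $F<2r$. The strata of the latter kind lie in $\Gr(t^rk[[t]])$, which is irreducible of dimension $f(j)$. Therefore $\calZ_0$ contains this Grassmannian.

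For $(z,R)\in\calT$, put $\m=R\cap u_zB_z$. These subspaces form a vector bundle over $\calT$. Hence the set $U$ of points at which the multiplication $\m\otimes_k\m\to u_z^2B_z$ is surjective is open in $\calT$. It contains the point of $\Gr(t^rk[[t]])$ with maximal ideal
$$kt^r+kt^{r+1}+\cdots+kt^{2r-j-1}+t^{2r}k[[t]],$$
because $2(2r-j-1)\ge3r-1$. So $U\cap\calZ$ is dense in $\calZ$. Under the product structure of Lemma \ref{collide}, the condition defining $U$ does not depend on $z\ne0$. Consequently a general $R\in Z$ satisfies $\m^2+J^{2\delta}=J^2$, and in particular $J^2\subseteq R$. Thus $Z\subseteq\Gr(J)$, and equality holds since the dimensions agree.

Such a general $R$ can be written as $k\oplus W\oplus J^2$, where $W$ is a subspace of dimension $r-j$ in $kt_1\oplus\cdots\oplus kt_r$. The equality above shows that $W^2=kt_1^2\oplus\cdots\oplus kt_r^2$, and then $W^m=kt_1^m\oplus\cdots\oplus kt_r^m$ for all $m\ge2$. So $R$ is the completion of the graded algebra $k[W]$, which is the coordinate ring of $r$ lines in $\mathbb A^{r-j}$.
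\end{proof}

We end the section with two examples.

\begin{ex}
Let $S=\langle6,7,8\rangle$. It has $9$ gaps, and those larger than $6$ are $9,10,11,17$. Hence $\ewt(S)=12$. The only element of $S$ below $17$ with two factorizations is $14=6+8=7+7$, and it lies in $M_\ell$ only for $\ell=3$. Therefore $\tau(S)=11<\ewt(S)$.
\end{ex}

\begin{ex}
For $\delta=1,2,\ldots,10$, the dimensions of $T_{\delta,1}$ are
$$0,\ 1,\ 2,\ 3,\ 4,\ 6,\ 8,\ 10,\ 12,\ 15.$$
When $\delta=3$, the dimension is attained by the projective plane $\Gr(t^3k[[t]])$. It is also attained by the family $k+ky+ky^2+t^6k[[t]]$, where $y=t^2+at^3+bt^5$ and $a,b\in k$. So, in general, not every component of maximal dimension is one of Mumford's families.
\end{ex}

\section{Dimension of $\calU_g^c$}\label{sec4}

In this section we fix $g\ge1$ and $c\ge1$. Let $C\in\calU_g^c(k)$, and number its irreducible components, its singular points, and the branches at each singular point. The {\it type} $\theta$ of this numbered curve consists of the following data:
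\begin{enumerate}[$(1)$]
\item the genera $h_1,\ldots,h_b$ of the components of the normalization, where $b\le c$;
\item the $\delta$-invariant $\delta_i\ge1$ and the number $r_i$ of branches of the $i$-th singular point, for $1\le i\le m$;
\item for each branch, the component on which it lies.
\end{enumerate}
We have $g=\sum_ah_a+\sum_i\delta_i-b+1$, and $\sum_i(r_i-1)\ge b-1$ since $C$ is connected. Hence
$$\sum_{i=1}^m\delta_i\le g+c-1,\qquad\sum_{i=1}^m(\delta_i+1-r_i)\le g.\eqno(*)$$
Equality holds in the first of these exactly when $b=c$ and all $h_a$ are zero. Only finitely many types occur.

We first count the parameters for each type. The construction is a coarse form of the stratification in \cite{BGS}.

\begin{prop}\label{strata}
For each type $\theta$ that occurs, the curves of type $\theta$ form a constructible subset of $\calU_g^c$ of dimension
$$3g-3+\sum_{i=1}^m\left(r_i+\dim T_{\delta_i,r_i}-3\delta_i\right).$$
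\end{prop}

\begin{proof}
We may assume that $m\ge1$. Let $\calP_\theta$ be the stack of smooth proper curves $\widetilde C$ with numbered connected components of genera $h_1,\ldots,h_b$, equipped with disjoint sections $p_{i\alpha}$ $(1\le i\le m,\ 1\le\alpha\le r_i)$ on the components prescribed by $\theta$. It is smooth, irreducible, and of finite type, and
$$\dim\calP_\theta=\sum_a(3h_a-3)+\sum_ir_i=3g-3+\sum_i(r_i-3\delta_i).$$
Let $\calJ_i$ be the ideal sheaf of the divisor $\sum_\alpha p_{i\alpha}$. The direct image of $\calO_{\widetilde C}/\calJ_i^{2\delta_i}$ is a vector bundle of algebras on $\calP_\theta$. Let $\calY_\theta\to\calP_\theta$ parametrize, for each $i$, a subbundle $R_i$ of corank $\delta_i$ which is a subalgebra and whose sections take the same value at $p_{i1},\ldots,p_{ir_i}$. This is a closed substack of a product of Grassmann bundles. Up to nilpotents, its fibers over $k$-points are $\prod_iT_{\delta_i,r_i}$. So $\dim\calY_\theta$ is the number in the statement.

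Over $\calY_\theta$, we pinch $\widetilde C$ along the subalgebras $R_i$ (\cite[Th\'eor\`eme 5.4]{F}). The structure sheaf of the resulting curve $C$ consists of the functions whose class modulo $\calJ_i^{2\delta_i}$ lies in $R_i$ for each $i$. The quotient $\calO_{\widetilde C}/\calO_C$ is locally free over the base. Hence $C$ is flat, and its formation commutes with base change. We obtain a morphism $\calY_\theta\to\calU_g^c$ whose image consists of the curves of type $\theta$.

An isomorphism of reduced curves over $k$ lifts uniquely to the normalizations. Therefore the groupoid of $k$-points of the fiber over $C$ is the finite set of numberings that give $C$ the type $\theta$. So the non-empty fibers have dimension zero. After pulling back to a smooth atlas of $\calU_g^c$, Chevalley's theorem and the theorem on the dimension of fibers show that the image is constructible of dimension $\dim\calY_\theta$.
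\end{proof}

For integers $\delta\ge1$ and $j\ge0$, we set
$$\chi(\delta,j)=j(\delta-2j)-2\delta+1=(j-2)(\delta-2j-4)-7.$$
Our second main result reads as follows.

\begin{thm}\label{global}
Let $\Theta=\max\{\chi(g+c-1,j)\mid0\le j\le g\}$. Then
$$\dim\calU_g^c=3g-3+\max\{0,\Theta\}.$$
\end{thm}

The next lemma shows that it pays to concentrate the singularities at one point.

\begin{lem}\label{chi}
Suppose that $\chi(\delta,j)\ge0$. Then we have the following.
\begin{enumerate}[$(1)$]
\item $j\ge3$ and $\delta>2j+4$.
\item $\chi(\delta',j)>\chi(\delta,j)$ for every $\delta'>\delta$.
\item If also $\chi(\delta',j')\ge0$, then $\chi(\delta+\delta',j+j')>\chi(\delta,j)+\chi(\delta',j')$.
\end{enumerate}
\end{lem}

\begin{proof}
For $j=0,1,2$, the values of $\chi(\delta,j)$ are $1-2\delta$, $-1-\delta$, and $-7$, which are negative. So $j\ge3$, and (1) and (2) follow from the second expression for $\chi$. For (3), we have
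$$\chi(\delta+\delta',j+j')-\chi(\delta,j)-\chi(\delta',j')=j(\delta'-2j')+j'(\delta-2j)-1,$$
which is positive by (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Put $D=g+c-1$, and let $\theta$ be a type that occurs. By Theorem \ref{main}, for each $i$ there is an integer $j_i$ with
$$0\le j_i\le\delta_i+1-r_i,\qquad\dim T_{\delta_i,r_i}=j_i(\delta_i+1-2j_i).$$
Then
\begin{equation}\label{term}
r_i+\dim T_{\delta_i,r_i}-3\delta_i\le\chi(\delta_i,j_i),
\end{equation}
with equality exactly when $r_i=\delta_i+1-j_i$. By $(*)$, we have $\sum_i\delta_i\le D$ and $\sum_ij_i\le g$.

Let $P$ be the set of indices $i$ with $\chi(\delta_i,j_i)\ge0$. If $P$ is empty, then $\sum_i\chi(\delta_i,j_i)\le0$. Otherwise, put $\delta=\sum_{i\in P}\delta_i$ and $j=\sum_{i\in P}j_i$. Lemma \ref{chi} gives
\begin{equation}\label{chain}
\sum_{i=1}^m\chi(\delta_i,j_i)\le\sum_{i\in P}\chi(\delta_i,j_i)\le\chi(\delta,j)\le\chi(D,j)\le\Theta.
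\end{equation}
Since there are finitely many types, Proposition \ref{strata} shows that $\dim\calU_g^c\le3g-3+\max\{0,\Theta\}$.

The smooth curves give the reverse inequality when $\Theta\le0$. Suppose that $\Theta>0$, and choose $j\in[0,g]$ with $\chi(D,j)=\Theta$. Put $r=D+1-j$, so that $r\ge c$. Take $c$ copies of $\mathbb P^1$, and choose $r$ points on them with at least one on each copy. Gluing these points by a member of $T_{D,r}$ produces a connected curve of arithmetic genus $D-c+1=g$. By Theorem \ref{main}, $\dim T_{D,r}\ge j(D+1-2j)$. Hence, by Proposition \ref{strata}, the curves of this type form a set of dimension at least $3g-3+\Theta$.
\end{proof}

\begin{rem}
For the singularities of Corollary \ref{unique}, which are unions of $r$ lines in $\mathbb A^N$ with $N=r-j$, we have $\chi(\delta,j)=(r-N-2)(N-5)-7$. The condition $\chi\ge0$ is the numerical condition for non-smoothability of general lines which appears in \cite{G}. The inequality \eqref{term} says that the same function bounds the contribution of every reduced curve singularity.
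\end{rem}

We close with two consequences. The first describes the largest components.

\begin{cor}\label{components}
Suppose that $\Theta>0$. Choose $j\in[0,g]$ with $\chi(g+c-1,j)=\Theta$, and a partition of $r=g+c-j$ into $c$ positive parts. Consider the curves obtained from $c$ copies of $\mathbb P^1$ by gluing $r$ points, distributed according to this partition, by a member of $\Gr(J)\subseteq T_{g+c-1,r}$. The closure of this family is an irreducible component of $\calU_g^c$ of maximal dimension, and every component of maximal dimension arises in this way. The singularity of its general member is a union of $r$ lines through the origin of $\mathbb A^{r-j}$.
\end{cor}

\begin{proof}
Suppose that the curves of type $\theta$ form a set of dimension $3g-3+\Theta$. Then equality holds in \eqref{term} and throughout \eqref{chain}. By Lemma \ref{chi}, there is only one singular point, and it has $\delta=D$ and $r=D+1-j$ with $\chi(D,j)=\Theta$. The equality $\delta=D$ means that there are $c$ components, all rational. Conversely, these types have maximal dimension by the proof of Theorem \ref{global}.

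For such a type we have $j\ge3$ and
$$0\le\chi(D,j)-\chi(D,j-1)=D-4j+2,$$
so that $r\ge3j-1$. Thus Corollary \ref{unique} applies to the fibers of $\calY_\theta\to\calP_\theta$. The subalgebras containing $\calJ_1^2$ form a Grassmann bundle over $\calP_\theta$. This bundle is irreducible of dimension $3g-3+\Theta$, and its complement in $\calY_\theta$ has smaller dimension. The assertions follow, because the fibers of $\calY_\theta\to\calU_g^c$ have dimension zero.
\end{proof}

The second is the case of integral curves.

\begin{cor}\label{integral}
Let $g\ge1$.
\begin{enumerate}[$(1)$]
\item If $g\le15$, then $\dim\calU_g^1=3g-3$, and the closure of the locus of smooth curves is the only irreducible component of this dimension.
\item If $g\ge16$, then $\dim\calU_g^1=\lfloor g^2/8\rfloor+g-2>3g-3$. There are two irreducible components of this dimension if $g\equiv2\pmod4$, and one otherwise.
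\end{enumerate}
\end{cor}

\begin{proof}
For fixed $\delta$, the maximum of $\chi(\delta,j)$ is $\lfloor\delta^2/8\rfloor-2\delta+1$, and it is attained exactly at the integers $j$ nearest to $\delta/4$. This maximum is negative for $1\le\delta\le15$ and positive for $\delta\ge16$.

If $g\le15$, then all $\delta_i$ are at most $15$. So the singular curves form a set of dimension less than $3g-3$, by Proposition \ref{strata} and \eqref{term}. Since the stack of smooth curves is irreducible, (1) follows.

If $g\ge16$, then $\Theta=\lfloor g^2/8\rfloor-2g+1>0$, and Theorem \ref{global} gives the dimension. By Corollary \ref{components}, the largest components correspond to the integers $j$ nearest to $g/4$. Different values of $j$ give different components, since their general members have different numbers of branches.
\end{proof}

\begin{rem}
\begin{enumerate}[$(1)$]
\item For $g=16$, the largest component of $\calU_g^1$ has dimension $46$, whereas the smooth curves depend on $45$ parameters. Its general member is a rational curve whose only singularity is a union of $13$ lines in $\mathbb A^9$.
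\item If $g\le2$, then $\dim\calU_g^c=3g-3$ for every $c$. If $g\ge3$, then the dimension grows linearly in $c$, with slope $g-2$ once $c$ is large. For instance, $\dim\calU_3^c=\max\{6,c-9\}$.
\end{enumerate}
\end{rem}

\end{document}
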